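\documentclass[12pt,twoside]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=false]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[The Freedman--He--Wang inequality in all dimensions]{The Freedman--He--Wang Inequality in All Dimensions and Quantitative Stability of the Hopf Link}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

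\noindent\textbf{Abstract.} \textit{Let $M^p,N^q\subset\R^{p+q+1}$, $1\le p\le q$, be disjoint closed oriented submanifolds with nonzero linking number. We prove the sharp inequality
\[
\int_M\int_N\frac{1}{|x-y|^{p+q}}\ \ge\ \frac{|\Sp^q|\,|\Sp^{p+q-1}|}{|\Sp^{q-1}|}.
\]
For curves in $\R^3$ this is the Freedman--He--Wang conjecture, which Agol, Marques and Neves proved by min-max theory. Our proof uses two intersecting minimal fillings instead. When $p=q$, the minimizers are the conformal images of the Hopf link, and we obtain their stability with the optimal exponent: if the energy exceeds the minimum by $\delta^2$, then in a suitable conformal position the points and tangent planes of the link are within $C\delta$ of those of the Hopf link in $L^2$. For curves this gives a $W^{1,2}$ estimate of order $\delta$.}

\tableofcontents

\section{Introduction}

For two disjoint closed submanifolds $M^p,N^q\subset\R^n$ with $n=p+q+1$, the cross energy is
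\[
E(M,N)=\int_M\int_N\frac{1}{|x-y|^{p+q}}.
\]
It is invariant under similarities. If $p=q$ it is invariant under all M\"obius transformations \cite{FHW,KS}, and it can be computed equally well in $\Sp^n\subset\R^{n+1}$ with the chordal distance. Write $\omega_k=|\Sp^k|$. The linking number $\lk(M,N)$ is the degree of the map $(x-y)/|x-y|$, whose Jacobian is at most the energy density. Hence
\begin{equation}\label{gauss}
E(M,N)\ge\omega_{p+q}\,|\lk(M,N)|.
\end{equation}
For linked curves in $\R^3$ this gives $4\pi$. Freedman, He and Wang \cite{FHW} conjectured that the true minimum is $2\pi^2$, the energy of the Hopf link
\[
\bigl(\Sp^p\times\{0\},\ \{0\}\times\Sp^p\bigr)\subset\Sp^{2p+1}
\]
with $p=1$. He \cite{He} reduced their conjecture to links with $\lk=\pm1$, and it was then settled as follows.

\begin{theorem}[Agol--Marques--Neves \cite{AMN}]\label{thm:AMN}
Every non-split link of two closed rectifiable curves in $\R^3$ has $E\ge2\pi^2$. Equality holds only for conformal images of the Hopf link.
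\end{theorem}

We answer two questions that this theorem leaves open. What is the least energy of a link with $\lk\ne0$ in the other dimensions? And how far from the Hopf link can a link of almost minimal energy be? To our knowledge, \eqref{gauss} was the only lower bound available for $(p,q)\neq(1,1)$. The closest work on the second question is that of C.~Li and R.~Li \cite{LL} for curves. They showed that the Hessian at the Hopf link is coercive modulo M\"obius motions, and that non-split \emph{critical} $H^2$ links with energy near $2\pi^2$ are minimizers.

The proof of Theorem~\ref{thm:AMN} does not carry over directly. It bounds $E$ below by the area of a min-max minimal surface and then applies the area bound of Marques and Neves \cite{MN} in $\Sp^3$. For $p=q>1$ one would need the corresponding bound for possibly singular minimal hypersurfaces of $\Sp^{2p+1}$. For $p\ne q$ the conformal invariance behind the min-max family is lost.

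Our stability theorem is modelled on that of Bi and Zhou \cite{BZ}, who proved linear stability of the Clifford torus for the Willmore energy. A Taylor expansion of the energy at the minimizer needs Lipschitz closeness, which a small energy gap does not provide. Their idea is to let the topological argument behind the lower bound select the conformal position. They show that the selected parameter stays away from the boundary of the conformal group. In that position the energy gap controls every nonnegative term discarded in a pointwise inequality, and these terms give the linear estimate.

Our stability argument resembles this scheme, with a different way of selecting the position. Regard $\R^n$ as the boundary of the upper half-space $\Hy^{n+1}$, whose points parametrize the translations and dilations of $\R^n$. Fill both $M$ and $N$ by currents that minimize Euclidean volume with the weight $h^{-q-1}$, where $h$ is the height. Since $M$ and $N$ are linked, the fillings meet, and we move a common point to $(0,1)$.

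The filling of $N$ is minimal for the hyperbolic metric. We deduce that the stereographic image $\widehat N\subset\Sp^n$ is \emph{balanced}, meaning that
\[
\int_{\widehat N}u\ \ge\ \omega_q\,u(0)\qquad\text{for every convex }u:\R^{n+1}\to[0,\infty).
\]
The energy kernel is convex in the variable of $\widehat N$, so the potential of $N$ is pointwise at least $\omega_q(1+|x|^2)^{-(p+q)/2}$. The weight is chosen so that the filling of $M$ gives a sharp lower bound for the integral of this function over $M$. When $p=q$, the terms discarded in this argument bound the volumes of the two components and the $L^2$ norm of $x\cdot y$. The linking integral on the sphere converts these bounds into control of the tangent planes.

Embeddedness plays no role. By an \emph{$m$-cycle} $M$ we mean a Lipschitz map from a closed oriented $m$-manifold, not necessarily connected, and we use the same letter for its image. Integrals over $M$ are taken against the Jacobian of the map. We write $\mu_M$ for the resulting volume measure in the target, $|M|$ for its total mass, and $\tau_M$ for the oriented unit tangent $m$-vector. A \emph{$(p,q)$-link} consists of a $p$-cycle and a $q$-cycle with disjoint images in $\R^{p+q+1}$ or $\Sp^{p+q+1}$.

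\begin{theorem}[Sharp inequality]\label{thm:main}
Let $1\le p\le q$, and let $(M,N)$ be a $(p,q)$-link in $\R^{p+q+1}$ with $\lk(M,N)\ne0$. Then
\[
E(M,N)\ \ge\ \Lambda_{p,q}:=\omega_q\int_{\R^p}\frac{dx}{(1+|x|^2)^{(p+q)/2}}=\frac{\omega_q\,\omega_{p+q-1}}{\omega_{q-1}}.
\]
The constant is optimal in every case:
\begin{enumerate}
\item[\rm(1)] If $p=q$, then $\Lambda_{p,p}=2^{-p}\omega_p^2$. Equality holds if and only if, after a conformal map to $\Sp^{2p+1}$, the volume measures of $M$ and $N$ are those of the Hopf link.
\item[\rm(2)] If $p<q$, the inequality is strict. The value $\Lambda_{p,q}$ is approached when $N$ is a round $q$-sphere and $M$ is a round $p$-sphere degenerating to the orthogonal $p$-plane through the centre of $N$.
\end{enumerate}
\end{theorem}

For example, the infimum is $8\pi$ for a curve and a surface in $\R^4$, and $4\pi^2$ for two surfaces in $\R^5$. The bound \eqref{gauss} gives $2\pi^2$ and $8\pi^2/3$. For $p=q=1$ the result is due to \cite{AMN}, and only the proof is new.

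In the next theorem, oriented planes through the origin are identified with unit simple multivectors.

\begin{theorem}[Quantitative stability]\label{thm:stab}
Let $(M,N)$ be a $(p,p)$-link in $\Sp^{2p+1}$ with $\lk(M,N)\neq0$ and
\[
E(M,N)\le 2^{-p}\omega_p^2+\delta^2,\qquad\delta\ge0.
\]
After a conformal transformation of $\Sp^{2p+1}$, there are orthogonal oriented $(p+1)$-planes $P,Q\subset\R^{2p+2}$ such that
\begin{enumerate}
\item[\rm(1)]
\[
\omega_p\le|M|\le\omega_p+C\delta^2,\qquad \omega_p\le|N|\le\omega_p+C\delta^2;
\]
\item[\rm(2)]
\[
\int_M|x\wedge\tau_M-P|^2+\int_N|y\wedge\tau_N-Q|^2\le C\delta^2;
\]
\item[\rm(3)]
\[
\int_M\dist(x,P)^2+\int_N\dist(y,Q)^2\le C\delta^2.
\]
\end{enumerate}
The constant $C$ depends only on $p$.
\end{theorem}

\begin{corollary}\label{cor:curves}
Let $\gamma_1,\gamma_2$ be disjoint closed rectifiable curves in $\Sp^3$ with nonzero linking number and $E\le2\pi^2+\delta^2$, where $0\le\delta\le1$. After a conformal transformation, possibly reversing orientation, their constant-speed parametrizations on $\R/2\pi\mathbb Z$ satisfy
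\[
\|\gamma_1-(\cos t,\sin t,0,0)\|_{W^{1,2}}+\|\gamma_2-(0,0,\cos t,\sin t)\|_{W^{1,2}}\le C\delta .
\]
\end{corollary}

The power of $\delta$ is optimal, as Proposition~\ref{prop:optimal} shows. We do not know whether the stronger bound $E\ge\Lambda_{p,q}|\lk|$ holds.

Several of our tools have precedents. Minimal fillings in hyperbolic space go back to Anderson \cite{An}. Bombieri and Simon \cite{BS} applied Euclidean minimal fillings to the Gehring link problem, and Bernstein and Ketover \cite{BK} recently used a filling argument in place of min-max for the Willmore energy. Nguyen \cite{Ng} proved monotonicity formulas in hyperbolic space weighted by the hyperboloid coordinates. The case $u\equiv1$ of the balancing inequality is the known visual volume bound found there, and Lemma~\ref{lem:second} is in the same spirit. Testing the first variation with a vector field that has a pole is the method of, for instance, Brendle and Hung \cite{BH}. Balancing by a conformal map originates with Hersch and with Li and Yau \cite{LY}. The spherical linking integral is due to Kuperberg \cite{Ku} and to DeTurck and Gluck \cite{DG}. Our proofs rely only on this last formula and on the basic theory of integral currents \cite{Si}.

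\medskip
\noindent\textbf{Outline of the paper.}
Section~2 introduces weighted fillings and proves the estimates that hold at each of their points.

Section~3 shows that the fillings of a link meet, and that the intersection points do not escape to the boundary of $\Hy^{n+1}$. This produces the balanced position.

Section~4 derives Theorems~\ref{thm:main} and \ref{thm:stab} and Corollary~\ref{cor:curves}, and proves that they are optimal.

The two appendices contain the construction of the fillings and of the radial functions used in Section~2.

\section{Preliminaries on Weighted Minimal Fillings}

In this section we show that every point of a filling imposes sharp integral inequalities on its boundary.

Let $\Hy=\{(x,h)\in\R^n\times\R:h>0\}$ carry the hyperbolic metric $\mathbf g=h^{-2}(dx^2+dh^2)$. Gradients, divergences, lengths of tangent vectors and the measures $\|S\|$ of currents in $\Hy$ refer to $\mathbf g$. Points of $\R^n$ and cycles in $\R^n$ are measured in the Euclidean metric. Put $o=(0,1)$ and $d=\dist_{\mathbf g}(o,\cdot)$, and set
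\[
w=\cosh d=\frac{1+|x|^2+h^2}{2h},\qquad X=\Bigl(\frac xh,\ \frac{|x|^2+h^2-1}{2h}\Bigr),\qquad \ell=\frac1h .
\]
The functions $(w,X)$ are the coordinates of the hyperboloid model, and $\ell=w-X_{n+1}$. Therefore
\begin{equation}\label{hess}
\nabla^2f=f\,\mathbf g\qquad\text{for }f=w,\ \ell,\ X_1,\dots,X_{n+1},
\end{equation}
and
\begin{equation}\label{grad}
|\nabla w|^2=w^2-1,\qquad|\nabla\ell|^2=\ell^2,\qquad\langle\nabla w,\nabla\ell\rangle=w\ell-1 .
\end{equation}
The map $X/w$ vanishes at $o$ and is smooth up to $\{h=0\}$. There it equals the inverse stereographic projection
\[
\xi(x)=\frac{(2x,\ |x|^2-1)}{1+|x|^2}\in\Sp^n .
\]
For a cycle $M$ in $\R^n$ we write $\widehat M=\xi(M)$, and we denote by $[M]$ the integral current defined by $M$.

Fix an integer $1\le m<n$ and a real number $s\ge0$.

\begin{definition}
Let $M$ be an $m$-cycle in $\R^n$ and let $\varepsilon>0$. An \emph{$s$-filling of $M$ at height $\varepsilon$} is an integral $(m+1)$-current $S$ with compact support in $\{h\ge\varepsilon\}$ and $\partial S=[M]\times\{\varepsilon\}$, such that
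\begin{equation}\label{firstvar}
\int\bigl(\dv_SV+2s\langle V,\nabla\log\ell\rangle\bigr)\,\ell^{2s}\,d\|S\|\ \le\ \varepsilon^{-m-2s}\int_M|V(x,\varepsilon)|
\end{equation}
for every smooth vector field $V$ on $\Hy$.
\end{definition}

\begin{proposition}\label{prop:exist}
Every $m$-cycle has an $s$-filling at every height $\varepsilon>0$.
\end{proposition}

The filling is found by minimizing $\int\ell^{2s}d\|S\|$. The details are in Appendix~\ref{app:exist}.

For $z=(x_0,h_0)\in\Hy$, put $M_z=(M-x_0)/h_0$. The isometry $(x,h)\mapsto(x-x_0,h)/h_0$ sends $z$ to $o$ and multiplies both sides of \eqref{firstvar} by $h_0^{2s}$. It therefore carries an $s$-filling of $M$ at height $\varepsilon$ to an $s$-filling of $M_z$ at height $\varepsilon/h_0$.

\begin{definition}
A smooth vector field $V$ on $\Hy\setminus\{o\}$ is an \emph{$s$-source of strength $\kappa\ge0$} if
\[
\dv_\Pi V+2s\langle V,\nabla\log\ell\rangle\ge0
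\]
for every tangent $(m+1)$-plane $\Pi$, and $|d^mV-\kappa\nabla d|\to0$ as $d\to0$.
\end{definition}

\begin{lemma}[Flux estimate]\label{lem:flux}
Let $S$ be an $s$-filling of $M$ at height $\varepsilon$, and let $V$ be an $s$-source of strength $\kappa$. If $z=(x_0,h_0)\in\spt S\setminus(M\times\{\varepsilon\})$ and $\eta=\varepsilon/h_0$, then
\[
\kappa\,\omega_m\le\eta^{-m-2s}\int_{M_z}|V(x,\eta)| .
\]
\end{lemma}

\begin{proof}
The right side is continuous in $z$ away from $M\times\{\varepsilon\}$, so it is enough to treat $\|S\|$-almost every $z$. We may thus assume that the blow-ups of $S$ at $z$ converge as varifolds to a plane of multiplicity $\theta\ge1$. By the invariance above we may also assume $z=o$.

Let $\zeta$ be smooth and nondecreasing, equal to $0$ on $(-\infty,\frac12]$ and to $1$ on $[1,\infty)$. For small $r$ we have $\zeta(d/r)=1$ on $M\times\{\eta\}$. Insert $\zeta(d/r)V$ into \eqref{firstvar} and drop the nonnegative term in which $\zeta$ is not differentiated. This gives
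\[
\eta^{-m-2s}\int_{M}|V(x,\eta)|\ \ge\ \int\frac1r\,\zeta'\Bigl(\frac dr\Bigr)\langle\nabla^Sd,V\rangle\,\ell^{2s}\,d\|S\| .
\]
Since $\ell(o)=1$ and $V=d^{-m}(\kappa\nabla d+o(1))$, the last integral converges as $r\to0$ to
\[
\theta\kappa\int_{\R^{m+1}}\zeta'(|y|)\,|y|^{-m}\,dy=\theta\kappa\,\omega_m .\qedhere
\]
\end{proof}

We need two kinds of sources. Both are built from the Green functions of $\Delta-\sigma(m+\sigma)$ on $(m+1)$-dimensional hyperbolic space. The following properties of these classical functions are verified in Appendix~\ref{app:green}. Write $I(m,a)=\int_{\R^m}(1+|x|^2)^{-a}dx$.

\begin{lemma}\label{lem:green}
Let $\sigma\ge0$ and $a=m+\sigma$. There is a smooth, positive, log-convex function $g=g_\sigma$ on $(1,\infty)$ such that:
\begin{enumerate}
\item[\rm(1)] $(w^2-1)g''+(m+1)wg'=\sigma(m+\sigma)g$;
\item[\rm(2)] $d^mg(\cosh d)\to0$ and $-d^mg'(\cosh d)\sinh d\to1$ as $d\to0$;
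\item[\rm(3)] as $w\to\infty$, we have $-wg'/g\to a$ and
\[
w^ag\ \longrightarrow\ c_\sigma:=\frac{\omega_m}{2^a(a+\sigma)\,I(m,a)} .
\]
\end{enumerate}
In particular $c_1=1/(m+2)$.
\end{lemma}

The first source works for every weight. It is what allows the two components to have different dimensions.

\begin{lemma}\label{lem:first}
The field $V=-\nabla\bigl(\ell^{-s}g_s(w)\bigr)$ is an $s$-source of strength $1$. Moreover,
\begin{equation}\label{firstlimit}
\lim_{h\to0}h^{-m-2s}|V(x,h)|=\frac{\omega_m}{I(m,m+s)}\,(1+|x|^2)^{-m-s}
\end{equation}
locally uniformly in $x$, and
\begin{equation}\label{firstbound}
h^{-m-2s}|V(x,h)|\le C(m,s)\,(1+|x|^2)^{-m-s}\qquad\text{wherever }w\ge2 .
\end{equation}
\end{lemma}

\begin{proof}
Write $g=g_s$, and regard $F(w,\ell)=\ell^{-s}g(w)$ as a function of two independent variables. Its logarithm is convex, so $F$ is convex. Let $G=F(w,\ell)$ be the corresponding function on $\Hy\setminus\{o\}$. By \eqref{hess},
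\[
\nabla^2G=(wF_w+\ell F_\ell)\,\mathbf g+\mathcal B,\qquad \mathcal B=F_{ww}\,dw^2+2F_{w\ell}\,dw\,d\ell+F_{\ell\ell}\,d\ell^2\ge0 .
\]
Thus $\tr_\Pi\mathcal B\le\tr\mathcal B$, and \eqref{grad} gives
\begin{align*}
\tr_\Pi\nabla^2G+2s\langle\nabla G,\nabla\log\ell\rangle
&\le(m+1)(wF_w+\ell F_\ell)+(w^2-1)F_{ww}+\ell^2F_{\ell\ell}\\
&\qquad+2s\ell F_\ell+2(w\ell-1)\Bigl(F_{w\ell}+\frac s\ell F_w\Bigr)\\
&=\ell^{-s}\bigl((w^2-1)g''+(m+1)wg'-s(m+s)g\bigr)=0 .
\end{align*}
Here we used $F_{w\ell}=-sF_w/\ell$. This is the required divergence inequality for $V=-\nabla G$.

Next,
\[
V=G\Bigl(-\frac{wg'}{g}\,\nabla\log w+s\,\nabla\log\ell\Bigr),
\]
and Lemma~\ref{lem:green}(2) shows that the strength is $1$. By \eqref{grad}, the vectors $\nabla\log w$ and $\nabla\log\ell$ have length at most $1$, and their inner product $1-1/(w\ell)$ tends to $1$ as $h\to0$. With $a=m+s$, Lemma~\ref{lem:green}(3) now gives
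\[
|V|=(a+s+o(1))\,c_s\,h^s\Bigl(\frac{2h}{1+|x|^2}\Bigr)^{a},
\]
which is \eqref{firstlimit}. On $\{w\ge2\}$ we have $|V|\le Ch^sw^{-a}$, which implies \eqref{firstbound}.
\end{proof}

Without the weight there is one source for each nonnegative convex function.

\begin{lemma}\label{lem:second}
Let $u:\R^{n+1}\to[0,\infty)$ be smooth and convex, and put $U=w\,u(X/w)$ and $g=g_1$. Then $V=g(w)\nabla U-U\nabla(g(w))$ is a $0$-source of strength $u(0)$, and
\begin{equation}\label{secondlimit}
\lim_{h\to0}h^{-m}|V(x,h)|=u(\xi(x))\Bigl(\frac2{1+|x|^2}\Bigr)^m
\end{equation}
locally uniformly in $x$.
\end{lemma}

\begin{proof}
The function $(w,X)\mapsto w\,u(X/w)$ is convex and homogeneous of degree one on $\{w>0\}$. Hence \eqref{hess} gives $\nabla^2U\ge U\mathbf g$. Since $g''\ge0$,
\[
\tr_\Pi\nabla^2(g(w))\le(w^2-1)g''+(m+1)wg'=(m+1)g .
\]
As $U$ and $g$ are nonnegative, it follows that
\[
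\dv_\Pi V=g\,\tr_\Pi\nabla^2U-U\,\tr_\Pi\nabla^2(g(w))\ge0 .
\]
By Lemma~\ref{lem:green}(2), the strength is $U(o)=u(0)$. Finally,
\[
V=u(X/w)\,(g-wg')\nabla w+wg\,\nabla\bigl(u(X/w)\bigr).
\]
Because $c_1=1/(m+2)$, we have $(g-wg')|\nabla w|=(1+o(1))w^{-m}$ and $wg=O(w^{-m})$ as $h\to0$. The hyperbolic gradient of $u(X/w)$ is $O(h)$, since this function is smooth up to $\{h=0\}$. This proves \eqref{secondlimit}.
\end{proof}

\section{Linking Implies a Balanced Position}

In this section $(M,N)$ is a $(p,q)$-link in $\R^n$ with $1\le p\le q$ and $\lk(M,N)\ne0$. For each $\varepsilon>0$ we choose, at height $\varepsilon$,
\[
\text{a $\tfrac{q-p}2$-filling $S_\varepsilon$ of $M$}\qquad\text{and}\qquad\text{a $0$-filling $T_\varepsilon$ of $N$.}
\]
In both cases $m+2s=q$. The topological input is the following standard fact.

\begin{lemma}\label{lem:meet}
The supports of $S_\varepsilon$ and $T_\varepsilon$ intersect.
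\end{lemma}

\begin{proof}
Write $S=S_\varepsilon$ and $T=T_\varepsilon$, and suppose that their supports are disjoint. Then the Euclidean direction map $\Gamma(z,z')=(z-z')/|z-z'|\in\Sp^n$ is smooth near $\spt S\times\spt T$. The current $\Gamma_\#(S\times T)$ has dimension $n+1$, so it vanishes. Taking its boundary gives
\[
\Gamma_\#(\partial S\times T)=\pm\,\Gamma_\#(S\times\partial T).
\]
The boundaries lie in $\{h=\varepsilon\}$ and the fillings lie in $\{h\ge\varepsilon\}$. Hence the left side is supported in the closed lower hemisphere, and the right side in the closed upper one. Both sides are therefore rectifiable $n$-currents supported in the equator $\Sp^{n-1}$, and so they vanish. Taking the boundary again gives $\Gamma_\#(\partial S\times\partial T)=0$. But this current is $\lk(M,N)\,[\Sp^{n-1}]\neq0$.
\end{proof}

Choose $z_\varepsilon=(x_\varepsilon,h_\varepsilon)\in\spt S_\varepsilon\cap\spt T_\varepsilon$. These points play the role of the maximizing conformal parameter in \cite{BZ}, and we must check that they do not degenerate.

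\begin{proposition}\label{prop:compact}
As $\varepsilon\to0$, the points $z_\varepsilon$ remain in a compact subset of $\Hy$.
\end{proposition}

\begin{proof}
Let $d_0=\dist(M,N)>0$ and $\varepsilon\le d_0/4$. Let $L$ be whichever of $M$ and $N$ is farther from $x_\varepsilon$, and let $m$ be its dimension. Then $r=\dist(x_\varepsilon,L)\ge d_0/2$. For $x\in L_{z_\varepsilon}$ and $\eta=\varepsilon/h_\varepsilon$ we have $|x|\ge r/h_\varepsilon$, so
\[
w(x,\eta)\ge|x|/\eta\ge r/\varepsilon\ge2 .
\]
Apply Lemma~\ref{lem:flux} to the filling of $L$ and the source of Lemma~\ref{lem:first}. Since $m+s=(m+q)/2$, the bound \eqref{firstbound} gives
\[
\omega_m\le C\int_{L_{z_\varepsilon}}(1+|x|^2)^{-(m+q)/2}\le C\,|L|\,\frac{h_\varepsilon^q}{(h_\varepsilon^2+r^2)^{(m+q)/2}} .
\]
This bounds $h_\varepsilon^2+r^2$ from above. As $r\ge d_0/2$, it also bounds $h_\varepsilon$ from below.
\end{proof}

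\begin{definition}
An $m$-cycle $L$ in $\Sp^n$ is \emph{balanced} if $\int_Lu\ge\omega_m\,u(0)$ for every convex function $u:\R^{n+1}\to[0,\infty)$.
\end{definition}

\begin{theorem}[Balanced position]\label{thm:position}
After a translation and a dilation of $\R^n$, the cycle $\widehat N$ is balanced and
\begin{equation}\label{Mbound}
\int_M(1+|x|^2)^{-(p+q)/2}\ \ge\ \int_{\R^p}(1+|x|^2)^{-(p+q)/2}\,dx .
\end{equation}
If $p=q$, then $\widehat M$ is balanced in the same position.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:compact}, there is a sequence $\varepsilon\to0$ along which $z_\varepsilon\to z\in\Hy$. Then $\eta=\varepsilon/h_\varepsilon\to0$. In particular $z_\varepsilon$ eventually lies off $\{h=\varepsilon\}$, so Lemma~\ref{lem:flux} applies at $z_\varepsilon$ to both fillings. We claim that $(M_z,N_z)$ has the stated properties.

Apply the lemma to $S_\varepsilon$ and the source of Lemma~\ref{lem:first}, and pass to the limit using \eqref{firstlimit}. The result is \eqref{Mbound} for $M_z$. Applying it to $T_\varepsilon$ and the sources of Lemma~\ref{lem:second}, we obtain from \eqref{secondlimit}
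\[
\omega_q\,u(0)\le\int_{N_z}u(\xi(y))\Bigl(\frac2{1+|y|^2}\Bigr)^q=\int_{\widehat{N_z}}u
\]
for every smooth convex $u\ge0$. Mollification removes the smoothness assumption. If $p=q$, then $S_\varepsilon$ is also a $0$-filling, and the same argument applies to $M$.
\end{proof}

\section{From the Balanced Position to Sharp Estimates}

We first prove the inequality. We then keep the terms that its proof discards in order to obtain stability.

\begin{proof}[Proof of the inequality in Theorem~\ref{thm:main} and of part \textup{(2)}]
Put the link in the position of Theorem~\ref{thm:position}, and set $a=(p+q)/2$ and $s=(q-p)/2$. Fix $x\in M$. For $y\in N$ and $\hat y=\xi(y)$, define
\[
A=1-\xi(x)\cdot\hat y=\frac{2|x-y|^2}{(1+|x|^2)(1+|y|^2)},\qquad B=1-\hat y_{n+1}=\frac2{1+|y|^2}.
\]
Then $|x-y|^2=(1+|x|^2)A/B$, and the volume element of $\widehat N$ is $B^q$ times that of $N$. Since $q-a=s$,
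\[
\int_N|x-y|^{-2a}=(1+|x|^2)^{-a}\int_{\widehat N}A^{-a}B^{-s}.
\]
The function $A^{-a}B^{-s}$ is positive and convex on $(0,\infty)^2$. Comparison with its tangent plane at $(1,1)$ gives
\begin{equation}\label{tangent}
A^{-a}B^{-s}\ge\bigl(1+a\,\xi(x)\cdot\hat y+s\,\hat y_{n+1}\bigr)_+ .
\end{equation}
The right side is a nonnegative convex function of $\hat y\in\R^{n+1}$, equal to $1$ at the origin. As $\widehat N$ is balanced,
\[
\int_N|x-y|^{-2a}\ge\omega_q\,(1+|x|^2)^{-a}.
\]
Integrating over $M$ and using \eqref{Mbound}, we obtain $E(M,N)\ge\Lambda_{p,q}$.

Now let $p<q$, and suppose that equality holds. Then \eqref{tangent} is an equality on $\spt\mu_M\times\spt\mu_N$. Since $s>0$, the function $A^{-a}B^{-s}$ is strictly convex, so $A=B=1$ there. This means that $|y|=1$ and $x\cdot y=0$. The set $\spt\mu_N$ has positive $\mathcal H^q$-measure and lies in the unit sphere, so it spans at least $q+1$ dimensions. Hence $[M]$ is a compactly supported $p$-cycle in a $p$-plane. By the constancy theorem $[M]=0$, which contradicts $\lk(M,N)\ne0$.

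For sharpness, write $\R^n=\R^p\times\R^{q+1}$, let $N=\{0\}\times\Sp^q$, and fix $e\in N$. For $R\ge1$, let $M_R$ be the $p$-sphere in $\R^p\oplus\R e$ with centre $Re$ and radius $R$. It meets the flat ball bounded by $N$ once, transversally, so $|\lk(M_R,N)|=1$. As $R\to\infty$, it converges locally smoothly to $\R^p\times\{0\}$. We have $\mu_{M_R}(B_r(0))\le Cr^p$ uniformly in $R$, so the part of $M_R$ outside a large ball $B_r(0)$ contributes at most $Cr^{-q}$ to the energy. Therefore $E(M_R,N)\to\Lambda_{p,q}$.
\end{proof}

For the rest of this section $p=q$ and $\omega=\omega_p$, and constants $C$ depend only on $p$. Let $(M,N)$ be as in Theorem~\ref{thm:stab}. Project stereographically from a point off the link, apply Theorem~\ref{thm:position}, and return to the sphere. After this conformal transformation, both $M$ and $N$ are balanced. For $x\in M$ and $y\in N$ we write
\[
c=x\cdot y\in[-1,1),\qquad\text{so that}\qquad 2^pE(M,N)=\int_M\int_N(1-c)^{-p}.
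\]

\begin{proposition}[Terms controlled by the energy gap]\label{prop:deficit}
In the balanced position,
\begin{gather}
0\le|M|-\omega\le C\delta^2,\qquad0\le|N|-\omega\le C\delta^2,\label{vol}\\
\int_M\int_Nc^2(1-c)^{-p}\le C\delta^2,\label{quad}\\
\Bigl|\int_M\int_Nc\,\Bigr|\le|M||N|-\omega^2\le C\delta^2 .\label{lin}
\end{gather}
\end{proposition}

\begin{proof}
Balancing with $u\equiv1$ gives $|M|,|N|\ge\omega$. Put
\[
\mathcal R(c)=(1-c)^{-p}-(1+pc)_+ .
\]
The function $(1-c)^p\mathcal R(c)$ extends continuously to $[-1,1]$. It is positive for $c\ne0$ and equals $\frac12p(p+1)c^2+O(c^3)$ near $0$. Hence $\mathcal R(c)\ge C^{-1}c^2(1-c)^{-p}$. Since $N$ is balanced, $\int_N(1+pc)_+\ge\omega$ for each $x\in M$. Therefore
\[
2^p\delta^2\ge2^pE(M,N)-\omega^2\ge\omega\,(|M|-\omega)+\int_M\int_N\mathcal R(c).
\]
This and the same estimate with $M$ and $N$ exchanged prove \eqref{vol} and \eqref{quad}.

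The second inequality of \eqref{lin} follows from \eqref{vol} if $\delta\le1$, and from $|M||N|\le4^pE(M,N)$ if $\delta>1$. For the first, use balancing with $u(x)=(1+v\cdot x)_+$ and $|v|=1$. On the sphere this function equals $1+v\cdot x$, so $|\int_Mx|\le|M|-\omega$. The same holds for $N$, and hence
\[
\Bigl|\int_M\int_Nc\,\Bigr|\le(|M|-\omega)(|N|-\omega)\le|M||N|-\omega^2 .\qedhere
\]
\end{proof}

These estimates do not yet involve tangent planes. To reach them we use the linking number a second time. Define the unit simple $(p+1)$-vectors
\[
\alpha(x)=x\wedge\tau_M(x),\qquad\beta(y)=y\wedge\tau_N(y),
\]
and let $*$ be the Hodge star of $\R^{2p+2}$. The linking integral on $\Sp^{2p+1}$ \cite{DG,Ku} states that
\begin{equation}\label{linkint}
\begin{gathered}
\pm\lk(M,N)=\int_M\int_N\varphi(c)\,\langle*\alpha,\beta\rangle,\\
\varphi(c)=\frac1{\omega_{2p+1}}\int_0^\infty\frac{t^p\,dt}{(1-2ct+t^2)^{p+1}},
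\end{gathered}
\end{equation}
where the sign depends only on orientation conventions. The double integral computes, up to sign, the degree of $(x,y,t)\mapsto(x-ty)/|x-ty|$. In \cite{DG} the kernel appears as
\[
\varphi(\cos\theta)=\frac1{\omega_{2p+1}\sin^{2p+1}\theta}\int_\theta^\pi\sin^p(\vartheta-\theta)\sin^p\vartheta\,d\vartheta,
\]
and the substitution $t=\sin(\vartheta-\theta)/\sin\vartheta$ gives the form above. The formula is stated there for smooth submanifolds. It extends to our cycles by dominated convergence. Indeed, by mollification and Whitney's theorem, a Lipschitz map from a closed $p$-manifold to $\Sp^{2p+1}$ is a uniform limit of smooth embeddings whose differentials converge boundedly almost everywhere.

The function $\varphi$ is smooth on $[-1,1)$. The beta integral and the identity $1-2ct+t^2=(1-t)^2+2t(1-c)$ give
\begin{equation}\label{phi}
\varphi(0)=\omega^{-2},\qquad0<\varphi(c)\le C(1-c)^{-p-1/2}.
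\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:stab}]
Part (1) is \eqref{vol}. Choose $\iota\in\{\pm1\}$ so that $J=\langle\iota*\alpha,\beta\rangle$ satisfies $\int_M\int_N\varphi(c)J=|\lk(M,N)|$. Up to sign, $J$ is the determinant of $2p+2$ unit vectors that include $x$ and $y$. Thus
\[
|J|\le|x\wedge y|=\sqrt{1-c^2},\qquad J=1-\tfrac12|\iota*\alpha-\beta|^2 .
\]
Let $k=\omega^2\varphi'(0)$. The functions $\omega^2\varphi(c)$ and $e^{kc}$ agree to first order at $c=0$. Using Taylor's theorem for $c\le\frac12$ and \eqref{phi} for $c\ge\frac12$, we get
\[
|\omega^2\varphi(c)-e^{kc}|\,|J|\le Cc^2(1-c)^{-p},\qquad e^{kc}\le1+kc+Cc^2(1-c)^{-p}.
\]
By \eqref{quad} and \eqref{lin}, it follows that
\begin{align*}
\omega^2\le\omega^2|\lk(M,N)|&\le\int_M\int_Ne^{kc}\Bigl(1-\frac12|\iota*\alpha-\beta|^2\Bigr)+C\delta^2\\
&\le\omega^2+C\delta^2-\frac{e^{-|k|}}2\int_M\int_N|\iota*\alpha-\beta|^2 .
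\end{align*}
Hence
\begin{equation}\label{twopoint}
\int_M\int_N|\iota*\alpha(x)-\beta(y)|^2\le C\delta^2 .
\end{equation}

Choose a point of $M$ at which $\alpha$ is defined and the inner integral in \eqref{twopoint} is at most its average. Let $P$ be the value of $\alpha$ there, and put $Q=\iota*P$. These are orthogonal oriented planes, and
\[
|M|\int_N|\beta-Q|^2\le C\delta^2 .
\]
The triangle inequality then gives
\[
|N|\int_M|\alpha-P|^2\le2\int_M\int_N|\iota*\alpha-\beta|^2+2|M|\int_N|\beta-Q|^2\le C\delta^2 .
\]
Since $|M|,|N|\ge\omega$, this proves (2). Part (3) follows from
\[
\dist(x,P)=|x\wedge P|=|x\wedge(P-\alpha)|\le|P-\alpha|
\]
and the same inequality on $N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(1)}]
Stereographic projection gives $I(p,p)=2^{-p}\omega$, so $\Lambda_{p,p}=2^{-p}\omega^2$. This is the energy of the Hopf link, on which $|x-y|^2=2$.

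Conversely, suppose that equality holds, and apply Theorem~\ref{thm:stab} with $\delta=0$. Then $\mu_M$ has mass $\omega$ and is supported in the great sphere $\Sp_P=P\cap\Sp^{2p+1}$. By the constancy theorem $[M]=j[\Sp_P]$ for an integer $j$, and $j\ne0$ because the linking number is nonzero. So $\mu_M$ dominates the volume measure of $\Sp_P$. The two measures have the same mass, and hence they agree. The same argument applies to $N$ and $Q$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:curves}]
Apply Theorem~\ref{thm:stab}, and parametrize $\gamma=\gamma_1$ by arclength on $[0,L]$, where $2\pi\le L\le2\pi+C\delta^2$. Identify $v\wedge v'$ with the skew map $z\mapsto(v\cdot z)v'-(v'\cdot z)v$. Then $(\gamma\wedge\gamma')\gamma=\gamma'$, so part (2) gives
\[
\|\gamma'-P\gamma\|_{L^2(0,L)}\le C\delta .
\]
Duhamel's formula yields $|\gamma(t)-e^{tP}\gamma(0)|\le C\delta$. The rotation $e^{tP}$ preserves the distance to $P$, so part (3) implies $\dist(\gamma(0),P)\le C\delta$. Choose a unit vector $v_1\in P$ with $|\gamma(0)-v_1|\le C\delta$. Then
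\[
\|\gamma-e^{tP}v_1\|_{W^{1,2}(0,L)}\le C\delta .
\]
Rescaling the parameter by $L/2\pi$ changes the circle $e^{tP}v_1$ by $O(\delta^2)$ in $C^1$. The same argument for $\gamma_2$ gives a unit vector $v_2\in Q$. It remains to apply the orthogonal map that sends $(v_1,Pv_1,v_2,Qv_2)$ to the standard basis.
\end{proof}

Finally we show that no other choice of conformal position improves the rate.

\begin{proposition}[Optimality of the exponent]\label{prop:optimal}
For small $t>0$ there are smooth $(p,p)$-links $(M_t,N_0)$ with $|\lk|=1$ and $E\le2^{-p}\omega^2+Ct^2$ that have the following property. If a conformal map $\Phi$ of $\Sp^{2p+1}$ satisfies $|\Phi(M_t)|\ge\omega$ and $|\Phi(N_0)|\ge\omega$, then
\[
\int_{\Phi(M_t)}\dist(x,P)^2\ge C^{-1}t^2\qquad\text{for every $(p+1)$-plane $P$ through the origin.}
\]
\end{proposition}

\begin{proof}
Let $(M_0,N_0)$ be the Hopf link and $f(x)=x_1x_2$. Set
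\[
M_t=\{\cos(tf(x))\,x+\sin(tf(x))\,e_{p+2}:x\in M_0\}.
\]
The energy is smooth in $t$ and minimal at $t=0$, which gives the upper bound for $E$.

The conformal factor of $\Phi$ is $(1-|v|^2)/|x-v|^2$ for some $v$ with $|v|<1$. For small $t$, one of the two components is at distance at least $\frac12$ from $v$. The volume assumption therefore keeps $|v|$ away from $1$, so $\Phi$ is uniformly bi-Lipschitz.

The round sphere $\Phi^{-1}(\Sp_P)$ lies in an affine $(p+1)$-plane. It therefore lies in a hyperplane $\{\nu\cdot x=b\}$ with unit normal $\nu=\nu'+\nu''e_{p+2}$, where $\nu'\in\R^{p+1}\times\{0\}$. Since $\dist(x,\Sp_P)\le2\dist(x,P)$ for $|x|=1$,
\[
C\int_{\Phi(M_t)}\dist(x,P)^2\ge\int_{M_0}\bigl(\nu'\cdot x\,\cos(tf)+\nu''\sin(tf)-b\bigr)^2 .
\]
The three summands are orthogonal in $L^2(M_0)$: the first is odd under $x\mapsto-x$, the other two are even, and $\sin(tf)$ has mean zero. So the right side is at least $C^{-1}(|\nu'|^2+t^2|\nu''|^2)\ge C^{-1}t^2$.
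\end{proof}

\appendix

\section{Proof of Proposition~\ref{prop:exist}}\label{app:exist}

Let $\lambda=m+1+2s$, and mark Euclidean quantities with the index $e$. Consider the weighted mass
\[
\mathbf M_s(S)=\int\ell^{2s}\,d\|S\|=\int h^{-\lambda}\,d\|S\|_e .
\]
Its first variation along $V$ is the left side of \eqref{firstvar}. In Euclidean terms it is
\[
\mathbf M_s'(V)=\int\Bigl(\dv^e_SV-\lambda\frac{dh(V)}h\Bigr)h^{-\lambda}\,d\|S\|_e .
\]
The map $\pi(x,h)=(x,\max\{h,\varepsilon\})$ is $1$-Lipschitz for the Euclidean metric and does not decrease $h$. Hence $\pi_\#$ does not increase $\mathbf M_s$.

Put $\rho=|x|^2+h^2/(2\lambda)$, let $\rho_0$ be its maximum on $M\times\{\varepsilon\}$, and let
\[
K=\{h\ge\varepsilon,\ \rho\le\rho_0+1\}.
\]
This set is compact and convex in the Euclidean sense, so $[M]\times\{\varepsilon\}$ bounds a cone in it. By the Federer--Fleming compactness theorem and lower semicontinuity of mass \cite{Si}, there is a minimizer $S$ of $\mathbf M_s$ among integral currents supported in $K$ with this boundary.

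We first show that the constraint on $\rho$ is not active. Let $\chi$ be smooth and nondecreasing, zero on $(-\infty,\rho_0]$ and positive elsewhere. The forward flow $\phi_t$ of $V=-\chi(\rho)\nabla^e\rho$ fixes $M\times\{\varepsilon\}$ and increases neither $|x|$ nor $h$. So $\pi\circ\phi_t$ maps $K$ into itself, and minimality gives $\mathbf M_s'(V)\ge0$. The Euclidean Hessian of $\rho$ has trace at least $2m$ on every $(m+1)$-plane, and $\lambda\,\partial_h\rho/h=1$. Therefore
\[
0\le\mathbf M_s'(V)\le-(2m-1)\int\chi(\rho)\,h^{-\lambda}\,d\|S\|_e ,
\]
and $\spt S\subset\{\rho\le\rho_0\}$.

Now let $V$ be any smooth vector field on $\Hy$. We may assume that it has compact support. Let $\phi_t$ be the flow of $-V$, and let $Z_t$ be the current swept out by $M\times\{\varepsilon\}$ during the time interval $[0,t]$. Then $\phi_{t\#}S-Z_t$ has the same boundary as $S$. For small $t>0$ its image under $\pi$ is supported in $K$. Hence
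\[
\mathbf M_s(S)\le\mathbf M_s(\phi_{t\#}S)+\mathbf M_s(Z_t).
\]
The area formula gives
\[
\mathbf M_s(Z_t)\le t\,\varepsilon^{-m-2s}\int_M|V(x,\varepsilon)|+O(t^2),
\]
while $\mathbf M_s(\phi_{t\#}S)=\mathbf M_s(S)-t\,\mathbf M_s'(V)+O(t^2)$. Dividing by $t$ and letting $t\to0$ proves \eqref{firstvar}.\qed

\section{The Radial Green Functions}\label{app:green}

Here we prove Lemma~\ref{lem:green}. Let $b=a-\frac{m+1}2\ge0$, and define
\[
\tilde g(w)=\int_{-1}^1(1-t^2)^b\,(w-t)^{-a}\,dt,\qquad w>1 .
\]
Each function $(w-t)^{-a}$ is log-convex in $w$, so $\tilde g$ is log-convex by H\"older's inequality. Direct differentiation gives
\begin{multline*}
(1-t^2)^b\bigl[(w^2-1)\partial_w^2+(m+1)w\,\partial_w-\sigma a\bigr](w-t)^{-a}\\
=-a\,\partial_t\bigl[(1-t^2)^{b+1}(w-t)^{-a-1}\bigr].
\end{multline*}
Integrating in $t$ shows that $\tilde g$ satisfies the equation in (1).

Let $\mathrm B$ be the beta function. The substitution $1-t=(w-1)r$ and dominated convergence give, as $w\to1$,
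\[
-\tilde g'(w)=(1+o(1))\,a\,2^b\,\mathrm B\bigl(b+1,\tfrac{m+1}2\bigr)\,(w-1)^{-(m+1)/2}.
\]
Since $\cosh d-1=(1+o(1))d^2/2$, the function
\[
g=\frac{\tilde g}{a\,2^a\,\mathrm B\bigl(b+1,\frac{m+1}2\bigr)}
\]
satisfies the second limit in (2). The first limit follows by integration.

As $w\to\infty$, we have $w^a\tilde g\to\mathrm B(\frac12,b+1)$ and $-w\tilde g'/\tilde g\to a$. Using $a-\frac m2=\frac{a+\sigma}2$, we find
\[
\lim_{w\to\infty}w^ag=\frac{\mathrm B(\frac12,b+1)}{a\,2^a\,\mathrm B(b+1,\frac{m+1}2)}
=\frac{2\sqrt\pi\,\Gamma(a)}{2^a(a+\sigma)\,\Gamma(a-\frac m2)\,\Gamma(\frac{m+1}2)} .
\]
This equals $c_\sigma$, because
\[
\omega_m=\frac{2\pi^{(m+1)/2}}{\Gamma(\frac{m+1}2)},\qquad I(m,a)=\frac{\pi^{m/2}\,\Gamma(a-\frac m2)}{\Gamma(a)} .
\]
The same two formulas give the closed form of $\Lambda_{p,q}$. Finally, stereographic projection gives
\[
I(m,m+1)=2^{-m-1}\int_{\Sp^m}(1-y_{m+1})=2^{-m-1}\omega_m,
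\]
so $c_1=1/(m+2)$.\qed

\end{document}
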